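\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F_{ob}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Overtwisted discs in open books of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every overtwisted open book contains a transverse overtwisted disc whose negative elliptic points of valence at most one are strongly essential. This was known for planar pages. We also prove that an open book supports a universally tight contact structure if its fractional Dehn twist coefficients are positive and none has the form $1/n$, and that this set of coefficients cannot be enlarged. In particular, coefficients greater than one imply tightness in every genus, which answers a question of Ito and Kawamuro.
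\end{abstract}

\maketitle

\section{Introduction}

Every contact structure on a closed oriented $3$-manifold is supported by an open book $(S,\phi)$ \cite{g}, but it is difficult to tell from the monodromy whether the structure is tight. Honda, Kazez and Mati\'c \cite{hkm1} showed that tightness forces $\phi$ to be right-veering. Hence the fractional Dehn twist coefficient (FDTC) $c(\phi,C)$ is non-negative at each boundary component $C$. In the other direction, one expects enough twisting to force tightness.

For planar $S$, Ito and Kawamuro \cite{ik} approached this problem by improving the position of an overtwisted disc. They deduced that a planar open book is tight when all its FDTCs exceed one, and asked whether the same holds in every genus. Our main theorem removes the planarity assumption from \cite[Theorem 1.1]{ik}.

\begin{theorem}\label{thm:main}
Let $(S,\phi)$ be any open book supporting an overtwisted contact structure. Then there is a transverse overtwisted disc $D$, with essential open book foliation, such that:
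\begin{description}
\item[(SE1)] Every vertex of $G_{--}(D)$ of valence at most one is strongly essential.
\end{description}
\end{theorem}

The terminology is recalled in Section~\ref{sec:review}. The proof rests on the following tightness criterion, in which $T_C$ is the right-handed Dehn twist along $C$.

\begin{theorem}\label{thm:tight}
Suppose that each component $C$ of $\partial S$ satisfies at least one of the following conditions.
\begin{enumerate}
\item[(a)] $c(\phi,C)>0$ and $c(\phi,C)\notin\{1,\frac12,\frac13,\dots\}$.
\item[(b)] $T_C^{-1}\phi$ is right-veering at $C$.
\item[(c)] The Nielsen--Thurston piece adjacent to $C$ is pseudo-Anosov with $n$ prongs at $C$, and $c(\phi,C)\geq 2/n$.
\end{enumerate}
Then $(S,\phi)$ supports a universally tight contact structure.
\end{theorem}

\begin{corollary}\label{cor:sharp}
For a set $A\subset\Q$ the following are equivalent.
\begin{enumerate}
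\item Every open book whose FDTCs all lie in $A$ is tight.
\item Every open book whose FDTCs all lie in $A$ is universally tight.
\item $A\subset\Q_{>0}\setminus\{1,\frac12,\frac13,\dots\}$.
\end{enumerate}
\end{corollary}

The case $A=\Q_{>1}$ answers the question of \cite{ik}, with a stronger conclusion even for planar pages.

Apart from \cite{ik}, the closest earlier result is due to Colin and Honda \cite{ch}. Using contact homology, they proved universal tightness for pseudo-Anosov $\phi$ satisfying (c); see Baldwin and Etnyre \cite[Theorem 4.5]{be} for disconnected binding. They also settled tightness for periodic monodromy. Theorem~\ref{thm:tight} allows arbitrary reducible monodromy, and it recovers the pseudo-Anosov case without holomorphic curves. For connected binding and pseudo-Anosov $\phi$ with $c\geq1$, Honda, Kazez and Mati\'c \cite{hkm2} obtain tightness from taut foliations. That method does not extend to disconnected binding \cite[Theorem 1.16]{be}.

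We follow \cite{ch} in using the suspension flow of the Nielsen--Thurston representative; see also Zung \cite{z}. Confoliations, and the tightness of contact connections over the plane, come from Eliashberg and Thurston \cite{et}. Our treatment of reducing tori is in the spirit of Colin's gluing theorem \cite{co}.

\begin{remark}
Condition (b) cannot be weakened to $c(\phi,C)\geq1$. Let $S$ be a sphere with four holes $C_1,\dots,C_4$, and let $E$ separate two of them from the other two. All FDTCs of $T_{C_1}\cdots T_{C_4}T_E^{k}$ equal one, and (b) holds exactly when $k\geq0$. This open book is overtwisted for $k\leq-2$ \cite[Theorem 4.1]{ikv}.
\end{remark}

\section{Review of arcs and open book foliations}\label{sec:review}

The page $S$ is compact, connected and oriented, and $\phi$ is the identity near $\partial S$. We write $M$ for the manifold of the open book, formed with the identification $(x,1)\sim(\phi(x),0)$. The binding is $B$, the fibration is $t:M\setminus B\to\R/\Z$, and the pages are $S_t$.

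Arcs in $S$ are properly embedded and oriented. The terminal point of an arc is its \emph{tip}. An arc is \emph{trivial} if it is boundary-parallel. For arcs with a common initial point we write $\alpha<\beta$ if $\beta$ is strictly to the right of $\alpha$. This is a total order on isotopy classes rel endpoints, preserved by mapping classes. It is the order of the endpoints of the lifts starting at a common point of the universal cover. An arc between two non-trivial arcs is non-trivial.

We say that $\phi$ is \emph{right-veering at $C$} if $\alpha\leq\phi(\alpha)$ for all arcs starting on $C$. Recall that $c(T_C^{-1}\phi,C)=c(\phi,C)-1$ when $S$ is not a disc.

\begin{lemma}[{\cite[Section 3]{hkm1}}]\label{lem:rv}
If $\phi$ is right-veering at $C$ then $c(\phi,C)\geq0$. The inequality is strict if the piece adjacent to $C$ is pseudo-Anosov.
\end{lemma}

\begin{lemma}[{\cite[Lemma 5.2]{hkm1}; see also \cite[Section 2]{ikv}}]\label{lem:chain}
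If $\alpha<\beta$, there are arcs $\alpha=\alpha_0<\dots<\alpha_k=\beta$ such that consecutive arcs meet only at their initial point.
\end{lemma}

We recall the following from \cite{ik1}. Let $F$ be an oriented surface bounded by a closed braid. The pages cut out a singular foliation on $F$. In general position, and in the absence of local extrema, this is an \emph{open book foliation} $\F(F)$. Its singularities are the \emph{elliptic} points $F\cap B$ and the \emph{hyperbolic} points, which are saddle tangencies with pages. Each has a sign. If $e_\pm$ and $h_\pm$ are their numbers, then
\begin{equation}\label{eq:sl}
\chi(F)=e_++e_--h_+-h_-,\qquad sl(\partial F,F)=-(e_+-e_-)+(h_+-h_-).
\end{equation}
A regular leaf is an \emph{a-arc}, joining a positive elliptic point to $\partial F$, a \emph{b-arc}, joining two elliptic points of opposite signs, or a \emph{c-circle}. We orient b-arcs \emph{from the negative to the positive} elliptic point. A positive saddle then attaches to the right side of a b-arc, and a negative saddle to the left side.

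An elliptic point is \emph{strongly essential} if all b-arcs incident to it are non-trivial. The foliation is \emph{essential} if no b-arc is boundary-parallel in $S_t\setminus\partial F$.

The graph $G_{--}(F)$ has the negative elliptic points as vertices, and one edge, made of two separatrices, through each negative hyperbolic point. An end of an edge on $\partial F$ is a \emph{fake} vertex. The graph $G_{++}(F)$ is defined similarly from the positive singularities. A \emph{transverse overtwisted disc} is a disc without c-circles for which $G_{--}$ is a tree without fake vertices and $G_{++}$ is a circle. It has $sl=1$. An open book is overtwisted if and only if it contains such a disc \cite[Proposition 4.2, Corollary 4.6]{ik1}.

\section{Outline of the proofs}

In \cite{ik} tightness is deduced from {\bf(SE1)}. We argue in the opposite direction.

In Section~\ref{sec:flow} we reduce universal tightness to the existence of a flow, adapted to the open book, whose lift to the universal cover is proper. In Section~\ref{sec:construction} we construct such a flow and prove Theorem~\ref{thm:tight}.

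In Section~\ref{sec:movie} we describe transverse overtwisted discs by movies of their b-arcs. If the open book is overtwisted then (b) fails somewhere. We use this to build a \emph{bud}, which is a model for a strongly essential vertex of valence one.

In Section~\ref{sec:graft} we find an overtwisted disc disjoint from the bud, and graft copies of the bud onto the ends of its tree. The proofs are completed in Section~\ref{sec:proof}.

\section{Proper flows and tightness}\label{sec:flow}

Near a binding component we use positively oriented coordinates $(\theta,\rho,t)$. Here $\theta\in\R/\Z$ runs positively along the binding, and $(\rho,t)$ are polar coordinates on the meridian disc. A smooth vector field $X$ on $M$ is \emph{adapted} if $dt(X)=1$ off $B$ and $X=\partial_t+\partial_\theta$ near $B$. A flow $\Phi_s$ is \emph{proper} if, for every compact $K$, the set of $s$ with $\Phi_s(K)\cap K\neq\emptyset$ is bounded.

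\begin{proposition}\label{prop:flow}
If an adapted vector field lifts to a proper flow on the universal cover $\widetilde M$, then $(S,\phi)$ supports a universally tight contact structure.
\end{proposition}

\begin{proof}
Suppose not. The group $\pi_1(M)$ is residually finite, by \cite{he} and geometrization, so some finite cover is overtwisted. The lifted open book supports the lifted contact structure, and therefore contains a transverse overtwisted disc. Lift it to a disc $D\subset\widetilde M$. After a small isotopy we may assume that $\theta$ is constant on $D$ near each elliptic point.

Choose a non-decreasing function $f$ with $f(\rho)=\rho^2$ near $0$ and $f(\rho)=1$ for $\rho\geq\rho_0$. Define
\[
\lambda=f(\rho)\,dt+(1-f(\rho))\,d\theta
\]
near $B$, and $\lambda=dt$ elsewhere. For small $\rho_0$ we have $\lambda(X)=1$ and $\iota_Xd\lambda=0$. The form $\lambda\wedge d\lambda$ equals $f'\,d\theta\wedge d\rho\wedge dt$ near $B$ and vanishes elsewhere. Also for small $\rho_0$, the lifted plane field $\ker\lambda$ is positively transverse to $\partial D$ and cuts out $\F(D)$, with the same signs. So $\partial D$ has self-linking number $1$ with respect to $\ker\lambda$.

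A proper $\R$-action is free. Thus $\widetilde M=O\times\R$, where $O$ is a simply connected surface and $X=\partial_z$. We have $\lambda=dz+\beta$ for a $1$-form $\beta$ on $O$, where $d\beta\geq0$ and $d\beta$ is not identically zero. By Stokes' theorem $O$ is not a sphere, so $O\cong\R^2$. For every $\e>0$ the form
\[
\alpha_\e=dz+\beta+\e\,x\,dy
\]
is a positive contact form. For small $\e$, the homotopy from $\ker\lambda$ to $\ker\alpha_\e$ stays transverse to $\partial D$. Hence $\partial D$ is a transverse unknot with $sl=1$ for $\ker\alpha_\e$.

Let $U\subset O$ be a closed disc with $D\subset U\times\R$. By Moser's theorem, $(U,d\beta+\e\,dx\wedge dy)$ embeds symplectically in the standard plane. After adding a function on $U$ to $z$, we obtain a contact embedding of $U\times\R$ in the standard $\R^3$. This contradicts Bennequin's inequality $sl\leq-1$ for unknots \cite{ben}.
\end{proof}

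\section{Construction of a proper flow}\label{sec:construction}

Assume the hypothesis of Theorem~\ref{thm:tight}, with $\chi(S)<0$. A minimal reducing system divides $S$ into annuli, lying around the reducing curves and along $\partial S$, and \emph{pieces} of negative Euler characteristic. On each piece the first return map is periodic or pseudo-Anosov, up to free isotopy. We first absorb certain pieces into solid tori around the binding.

\begin{definition}
Let $S_0$ be a connected union of pieces together with all annuli adjacent to them. Suppose that, after isotopy, $\phi$ restricts to a diffeomorphism $\phi_0$ of $S_0$ fixing $\partial S_0$ pointwise. Suppose also that $M$ is the union of the mapping torus of $\phi_0$ and solid tori $V_E$, one for each component $E$ of $\partial S_0$. Let $(\theta,t)$ be product coordinates on $\partial V_E=E\times S^1$, with $E$ oriented as the boundary of $S_0$. We call $S_0$ \emph{admissible} if for every $E$:
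\begin{description}
\item[(A1)] $c_E:=c(\phi_0,E)>0$.
\item[(A2)] There is a closed $1$-form $\eta_E$ on $V_E$ which is a positive multiple of $d\theta$ near each binding component in $V_E$, and is nowhere a non-positive multiple of $dt$. Near $\partial V_E$ it equals $d\theta+a_E\,dt$, where $a_E\in\Q_{\geq0}$, and $a_E=0$ only if $E\subset\partial S$.
\end{description}
\end{definition}

The surface $S$ is admissible with $\eta_E=d\theta$, since (b) implies $c(\phi,C)\geq1$.

Let $S_0$ be admissible. Each $E$ is separated by an annulus from a piece $P$ of $S_0$. We say that $E$ \emph{faces} $P$, and that $P$ is \emph{outer}. Outer pieces are invariant. Let $V_E^+$ be the union of $V_E$ and the mapping torus of this annulus. Extend $\theta$ and $\eta_E=d\theta+a_E\,dt$ across the added collar. Let $M_P$ be the union of the mapping torus of $P$ and all $V_E^+$ with $E$ facing $P$.

Write $c_E=k/n$, where $n$ is the order of the monodromy of $P$ in the periodic case and the number of prongs at $E$ in the pseudo-Anosov case. In the coordinates $(\theta,t)$, the class $(k,n)$ is then a regular Seifert fiber or the degeneracy locus, respectively. (The degeneracy locus is the union of the closed orbits through the stable prongs.) Write $a_E=p/m$ in lowest terms. The meridian of $V_E^+$ is annihilated by $\eta_E$, so it is $(-p,m)$. The two classes have intersection number
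\[
d_E=km+pn\geq1.
\]
If $d_E=1$ then $p=0$ and $k=1$. So $E$ is a component of $\partial S$ at which (a) and (c) fail. Applying Lemma~\ref{lem:rv} to $T_E^{-1}\phi$, we conclude:
\begin{itemize}
\item[$(*)$] If $d_E=1$, then $E\subset\partial S$ satisfies (b), $c_E=1$, and the monodromy of $P$ is the identity.
\end{itemize}

\begin{lemma}\label{lem:peel}
There is an admissible $S_0$ such that $M_P$ is not a solid torus for any periodic outer piece $P$. Moreover, $\phi$ is the identity on each piece outside $S_0$, and a positive power of a Dehn twist on each annulus outside $S_0$.
\end{lemma}

\begin{proof}
Start with $S_0=S$. Suppose that $P$ is periodic and outer and that $M_P$ is a solid torus. We show how to remove $P$; the lemma then follows by induction.

The manifold $M_P$ is Seifert fibered. Its base is obtained from the orbifold $P/\phi$ by attaching, for each $E$ facing $P$, a disc with a cone point of order $d_E$. This base must be a disc with at most one cone point. If all $d_E\geq2$, then $P/\phi$ is an annulus without cone points, contradicting $\chi(P)<0$. So $d_C=1$ for some $C$ facing $P$, and $(*)$ applies. We may therefore take $\phi$ to be the identity on $P$. Exactly one boundary curve $E'$ of $P$ is not parallel to $\partial S_0$.

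Remove from $S_0$ the piece $P$ and the annuli between $P$ and $\partial S_0$. These annuli carry $c_E>0$ full twists. Call the result $S_0'$, with monodromy $\phi_0'$, and put $V_{E'}=M_P$.

We check {\bf(A2)}. On $\partial V_E^+$, the coordinate $\vartheta$ coming from the product $P\times S^1$ may be taken to satisfy $\theta=\vartheta+c_Et$. Thus
\[
\frac{\eta_E}{c_E+a_E}=dt+\frac{d\vartheta}{c_E+a_E}.
\]
Choose a closed form $\kappa$ on $P$ extending the forms $d\vartheta/(c_E+a_E)$ and equal to a constant multiple of $d\theta$ near $E'$. By Stokes' theorem the constant is $\sum_E(c_E+a_E)^{-1}>0$. Gluing $dt+\kappa$ to the rescaled forms $\eta_E$, and dividing by this constant, gives $\eta_{E'}$.

For {\bf(A1)}, we claim that $\phi_0'$ is right-veering at $E'$. Suppose that $\phi_0'(x)<x$ for an arc $x$ starting on $E'$. Prolong $x$ backwards across $P$ to $C$. If its tip is not on $\partial S$, also prolong it forwards to $\partial S$, crossing each removed piece at most once. Distinct lifts of the forward prolongation leave the first piece through distinct lifts of its boundary curves, so prolonging preserves the order. The map $T_C^{-1}\phi$ is the identity on the removed pieces and on the annulus along $C$. It therefore sends the prolonged arc to the left, contradicting (b).

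By Lemma~\ref{lem:rv}, $c_{E'}\geq0$, and equality can hold only if the next piece is periodic. In that case the monodromy would be the identity on both sides of $E'$, with no twisting between them. This contradicts the minimality of the reducing system.
\end{proof}

A pseudo-Anosov map induces a diffeomorphism of the compact surface obtained by blowing up its punctures and singular points to circles of directions. We use the following result of Fried \cite{fr} and Fenley and Mosher \cite[Section 4]{fm}; see also \cite{bm}.

\begin{theorem}\label{thm:fried}
Let $N$ be the mapping torus of such a blown-up map. On each boundary torus choose a slope meeting the degeneracy locus at least twice. Collapsing the tori along suitable fibrations by circles of these slopes gives a closed manifold $\widehat N$. After a time change, the suspension flow descends to a pseudo-Anosov flow on $\widehat N$, and the tori become closed orbits. The lift of this flow to the universal cover is orbit equivalent to translation on $\R^2\times\R$. In particular it is proper, and closed orbits have infinite order in $\pi_1(\widehat N)$.
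\end{theorem}

\begin{proposition}\label{prop:proper}
Let $S_0$ be as in Lemma~\ref{lem:peel}. Unless $S_0$ contains only one piece and that piece is periodic, there is an adapted vector field whose lifted flow on $\widetilde M$ is proper.
\end{proposition}

\begin{proof}
Choose a smooth representative of the monodromy as follows. On a periodic outer piece it has finite order. On a pseudo-Anosov outer piece it is the blown-up map, outside discs replacing the singular points. Elsewhere it is arbitrary. Let $X$ be its suspension outside the solid tori $V_E^+$.

On $\partial V_E^+$ the return map has translation number $c_E>0$, so it moves every point forward. We may thus choose $\theta$ there so that $d\theta(X)>0$, and hence $\eta_E(X)>0$. By {\bf(A2)} and a partition of unity, $X$ extends to an adapted vector field with $\eta_E(X)>0$ on all of $V_E^+$.

We use two observations. First, if a compact invariant submanifold carries a closed $1$-form positive on $X$, then the flow on its universal cover is proper. Indeed, a primitive of the form increases at a rate bounded away from zero. Second, a flow is proper if it is proper on each member of a locally finite cover by closed invariant sets.

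We claim that, for each outer piece $P$, the boundary of $M_P$ is incompressible and the flow on the universal cover $\widetilde M_P$ is proper.

Suppose that $P$ is periodic. Then $M_P$ is a Seifert manifold with non-empty boundary which is not a solid torus. Its boundary is therefore incompressible, and its regular fiber has infinite order. The orbits in the mapping torus of $P$ are the fibers, so the flow is proper on the preimage of this mapping torus in $\widetilde M_P$. Each $V_E^+$ contains a regular fiber and is thus $\pi_1$-injective. The two observations prove the claim.

Suppose that $P$ is pseudo-Anosov. Then $M_P$ is the union of $N$ and solid tori, namely the $V_E^+$ and the mapping tori of the discs. Each carries a closed form positive on $X$, either $\eta_E$ or $dt$. Their meridians meet the degeneracy locus at least twice, by $(*)$ and because singular points have at least three prongs. On the tori of $\partial M_P$ choose any slopes with the same property.

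The collapse $N\to\widehat N$ extends to a map $q:M_P\to\widehat N$ which sends each solid torus onto a closed orbit by a homotopy equivalence. By Theorem~\ref{thm:fried} these solid tori are $\pi_1$-injective in $M_P$. On $N$ the map $q$ intertwines the two flows up to a bounded time change. Lifting $q$ shows that the flow is proper on the preimage of $N$, and hence on $\widetilde M_P$. Finally, an element of the fundamental group of a boundary torus which dies in $M_P$ also dies in $\widehat N$, so it is a multiple of the chosen slope. Since that slope can be changed, the element is trivial. This proves the claim.

The closure of the complement of all the $M_P$ is a mapping torus whose fiber has no disc component. Its boundary is incompressible, and $dt(X)=1$ on it. We have now cut $M$ along invariant incompressible tori. So $\widetilde M$ is a locally finite union of universal covers of the parts, and the flow is proper on each.
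\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
If $S$ is a disc we have the standard $S^3$. By Propositions~\ref{prop:flow} and~\ref{prop:proper}, two cases remain: $S$ is an annulus, or $S_0$ contains a single piece which is periodic. In both cases some power of $\phi$ is a product of right-handed twists along disjoint curves which include all boundary curves. By Neumann and Pichon \cite[Theorem 2.1]{np}, every such open book is the Milnor open book of a holomorphic function on a normal surface singularity. It supports the canonical contact structure of the link \cite{cnp}, which is universally tight \cite{lo}.
\end{proof}

\section{Movie presentations and buds}\label{sec:movie}

The next definition keeps only the b-arcs from the movie presentations of \cite{ik1}.

\begin{definition}
A \emph{movie} on a finite set $\mathcal V\subset\partial S$ is a family $\Gamma_t=\{b_v\}_{v\in\mathcal V}$, $t\in[0,1]$, of systems of disjoint arcs, where $b_v$ starts at $v$ and $\phi(\Gamma_1)=\Gamma_0$. It changes by isotopy rel endpoints and, at finitely many distinct times, by the following moves.
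\begin{itemize}
\item A \emph{right} (\emph{left}) \emph{move} replaces $b_v$ by an arc which meets the old system only at $v$, and leaves $v$ to the right (left) of $b_v$.
\item A \emph{switch} surgers two distinct arcs $b_u,b_v$ along a path in the complement of $\Gamma_t$ joining their left sides. The two arcs exchange tips.
\end{itemize}
The \emph{graph} of the movie has vertex set $\mathcal V$ and an edge $uv$ for each switch. A movie is \emph{overtwisted} if its graph is a tree, it has no left move, and it has at least one right move. A \emph{bud} is a movie with one vertex and exactly one left move, all of whose arcs are non-trivial.
\end{definition}

Follow a tip as $t$ increases. At a switch pass to the arc which inherits it, and at a right or left move pass to the new tip. Without switches this would trace out one circle for each vertex. When the graph is a tree, each switch merges two circles, and we obtain a single circle, the \emph{tour}.

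If there are right or left moves, they divide the tour into intervals on which the tip is constant. A tip is unused just before it is created. Hence each interval is shorter than one turn, and intervals with the same tip do not overlap in time. Sliding tips slightly, we may assume that different intervals have different tips.

The next lemma extends a construction in \cite[Theorem 2.4]{ikv}.

\begin{lemma}\label{lem:disc}
Up to slight sliding of tips, the arcs of an overtwisted movie are the b-arcs of a transverse overtwisted disc $D$ with essential foliation, and $G_{--}(D)$ is the graph of the movie.
\end{lemma}

\begin{proof}
At each tip, place a short a-arc in the pages where the tip is unused. To realize a right move at $v$, stretch the a-arc at the new tip backwards along the new arc until it is close to $v$. Perform a positive saddle with $b_v$, and shrink the resulting a-arc to the old tip. Realize each switch by a negative saddle.

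We obtain a connected oriented surface without c-circles, bounded by a closed braid. Its graph $G_{--}$ is the given tree, and $G_{++}$ is a circle following the tour. By \eqref{eq:sl} its Euler characteristic is one, so it is a transverse overtwisted disc.

To make the foliation essential, first modify the movie at each tip $w$. Create the tip at a point $w'$ just to the left of $w$, and slide it to $w$ at once by a right move. Just before the tip disappears, slide it to a point $w''$ just to the right of $w$. Here left and right refer to the arc.

Now every trivial arc encloses another positive elliptic point. This is clear unless the arc ends at $w'$ and cuts off a disc on its left, or ends at $w''$ and cuts off a disc on its right. In these cases the disc contains the tip of the preceding or following arc, respectively. An innermost trivial b-arc therefore encloses an a-arc, and with it a point of $\partial D$.
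\end{proof}

If we realize the left move by a negative saddle with an a-arc, the same construction turns a bud into an embedded disc. This disc lies arbitrarily close to the union of the arcs of the bud.

The next lemma is a version of the construction in \cite[proof of Theorem 4.3]{ik1}.

\begin{lemma}\label{lem:extract}
Let $F$ be a disc bounded by a closed braid with $sl=1$, such that $\F(F)$ has no c-circles. Then every neighborhood of $F$ contains an overtwisted movie.
\end{lemma}

\begin{proof}
By \eqref{eq:sl} we have $e_--h_-=1$. So some component of $G_{--}(F)$ is a tree without fake vertices. Let $\Gamma_t$ consist of the b-arcs starting at its vertices. Negative saddles involving $\Gamma_t$ are switches. A positive saddle involving one arc of $\Gamma_t$ is a right move.

Call a positive saddle \emph{double} if it involves two arcs $b_1,b_2$ of $\Gamma_t$, with tips $w_1,w_2$. We can replace it by two right moves. First $b_1$ turns along the saddle and follows the right side of $b_2$, ending just to the right of $w_2$. Then $b_2$ takes the old end of $b_1$, ending anywhere near $w_1$. Thus one of the two tips, which we may choose, can be repositioned freely.

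For the movie to close up, it suffices to reposition each tip once per turn. A tip which is sometimes unused can be repositioned when it is created. Call the other tips \emph{busy}.

Let $H$ be the graph whose vertices are the tips and whose edges are the double saddles. Suppose that a component of $H$ contains only busy tips. The tour, continued through each double saddle at the same vertex, never leaves this component. Then all tips are busy, and $\Gamma_t$ sweeps out a closed surface in $F$, which is impossible.

So there is at least one right move, and every busy tip is joined in $H$ to a tip which is not busy. Reposition each busy tip at the first edge of a shortest such path. Different tips use different edges.
\end{proof}

\begin{proposition}\label{prop:bud}
Suppose that $S$ is not a one-holed torus and that $\psi=T_C^{-1}\phi$ is not right-veering at $C$. Then $(S,\phi)$ has a bud.
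\end{proposition}

\begin{proof}
It suffices to find non-trivial arcs $y'<y$, meeting only at their initial point, with $\phi(y')<y$. The bud then starts at $y$, makes a left move to $y'$, and reaches $\phi^{-1}(y)$ by the right moves of Lemma~\ref{lem:chain}.

Take an arc $x$ from $v\in C$ with $\psi(x)<x$. It is non-trivial. Choose a chain $\psi(x)=x_0<\dots<x_k=x$ as in Lemma~\ref{lem:chain}. Every arc $y'$ with $x_0\leq y'\leq x_k$ satisfies $\psi(y')\leq x_0$ and $\psi(y')<y'$.

\smallskip
{\bf Case 1}: Some such $y'$ ends on another boundary component. Let $y$ be $T_C(y')$ with its tip slid slightly to the left. Then $y$ meets $y'$ only at $v$. Since $\phi(y')<T_C(y')$ and these two arcs have the same tip, we get $\phi(y')<y$.

\smallskip
{\bf Case 2}: All such arcs end on $C$. Cut $S$ along $x_i\cup x_{i+1}$, and let $R_i$ be the component containing the corner between them at $v$. We claim that some $R_i$ is not a disc.

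If $R_i$ is a disc, its boundary contains two, three or four of the four sides of the two arcs. With four sides, $S$ would be a one-holed torus. With three, regluing the two sides of the same arc would exhibit a component of $\partial S$ meeting that arc but not the other. This is impossible, since all endpoints lie on $C$. With two sides, $x_{i+1}$ is obtained from $x_i$ by sliding its tip to the right within the interval $C\setminus\{v\}$. This cannot happen for every $i$, because $x_0$ and $x_k$ have the same tip. The claim follows.

Choose a homotopically non-trivial simple closed curve $\gamma\subset R_i$, and a simple path $\delta\subset R_i$ from the corner to $\gamma$. A regular neighborhood of $C\cup\delta\cup\gamma$ is a pair of pants. Let $\Sigma$ be the component of its complement on the far side of $\gamma$. It is not a disc. Since $S$ is not a one-holed torus, $\Sigma$ contains a component of $\partial S$ or has positive genus.

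Consider an arc which follows $\delta$ and crosses $\gamma$ essentially. The endpoints of the lifts of its images under $T_\gamma^j$ converge, as $j\to\infty$, to the end of the lifted ray which follows $\delta$ and then winds around $\gamma$. This ray lies in $R_i$. So for large $j$ the twisted arc lies between $x_i$ and $x_{i+1}$. As we are not in Case 1, $\Sigma$ contains no component of $\partial S$. Hence it has positive genus, and $\gamma$ is not boundary-parallel.

Take two disjoint arcs $u,y'$ which follow $\delta$, run along two dual curves of a handle of $\Sigma$, and return along $\delta$. Their endpoints lie on a short segment of $C$, in the order
\[
u(0),\quad y'(1),\quad u(1),\quad y'(0)=v
\]
from left to right. Replace both by their images under a high power of $T_\gamma$. Then $x_i<y'<x_{i+1}$. Also, the lift of $u$ ends on a boundary line $\Lambda'$ of the universal cover strictly to the right of the line $\Lambda$ on which the lift of $x_i$ ends.

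Let $y$ leave $v$ to the right, run around $C$ to $u(0)$, and then follow $u$. It is non-trivial and meets $y'$ only at $v$. Let $\tau$ be the deck transformation given by one turn around $C$. The lifts of $T_C(x_i)$ and $y$ end on $\tau\Lambda$ and $\tau\Lambda'$, respectively. Therefore
\[
\phi(y')=T_C\psi(y')\leq T_C(x_0)\leq T_C(x_i)<y.\qedhere
\]
\end{proof}

\section{Grafting buds onto an overtwisted disc}\label{sec:graft}

We call two movies \emph{disjoint} if they have no common vertex and their union is a movie.

\begin{proposition}\label{prop:disjoint}
In an overtwisted open book, every bud is disjoint from some overtwisted movie.
\end{proposition}

\begin{proof}
Let $Y\subset M$ be the union of the arcs $y_t$ of the bud, including both the old and the new arc at each move. Let $L$ be the boundary of a transverse overtwisted disc. In general position $L\cap Y$ is finite, and its points lie in distinct pages in which no move occurs. We remove these points one at a time.

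Suppose that $L$ crosses $y_t$. Let $p$ be the initial point of $y_t$ if the crossing is from left to right, and the tip of $y_t$ otherwise. By a braid isotopy, push the crossing along $y_t$ into a small ball about $p$ containing no other part of $L$. In both cases the strand passes $p$ in the positive direction of the binding. Pushing it across the binding is therefore a positive stabilization, and preserves $sl$.

The strand now makes one extra turn around $B$ inside the ball, and we may choose when during this turn it passes $p$. If $p$ is the tip, choose a time at which $p$ is unused. If $p$ is the initial point, keep the strand to the left of the arcs until the left move, and let it lie between the new and the old arc at that moment. It is then to the right of the new arc, and we keep it on the right. This removes the crossing and creates no others.

Now $L\cap Y=\emptyset$, and $L$ still bounds a disc $F$ with $sl=1$. Realize the bud by a disc $W$ disjoint from $L$. An isotopy supported near $W$ shrinks $W$ to a small disc missing $F$. Applying its inverse to $F$ makes $F$ disjoint from $W$ without moving $L$.

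By \cite[Theorem 2.5, Proposition 2.6]{ik1}, we can isotope $F$ rel boundary to have an open book foliation without c-circles. That isotopy consists of small perturbations and finger moves. The finger moves are supported near freely chosen generic paths in the pages from points of $F$ to the binding. Every component of every $S_t\setminus W$ meets the binding, so we can choose these paths to avoid $W$. Lemma~\ref{lem:extract} completes the proof.
\end{proof}

\begin{proposition}\label{prop:graft}
Consider a disjoint union of an overtwisted movie and some buds. Let $v$ be a vertex of the overtwisted movie and $v'$ the vertex of a bud. We can join $v$ to $v'$ by a path of new vertices of valence two so that the enlarged movie is overtwisted and disjoint from the other buds. The arcs at $v'$ do not change.
\end{proposition}

\begin{proof}
Let $\Gamma_t$ denote the whole union. Its vertices and tips, over all times, divide $\partial S$ into \emph{gaps}. Call two gaps \emph{adjacent} if they lie in the same component of $S\setminus\Gamma_t$ for some $t$ at which no move occurs. The two gaps bordering a tip are adjacent, because every tip is sometimes unused. The regions on the two sides of an arc contain the two gaps bordering its tip. Since $S$ is connected, any two gaps are joined by a chain of adjacent gaps.

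Fix a time $t_0$ at which no move occurs, and let $w$ be the tip of $b_v$ at that time. Let $y\to y'$ be the left move at $v'$. Choose a chain of adjacent gaps $g_0=g_1,g_2,\dots,g_k$, where $g_0$ borders $w$ on the left side of $b_v$, and $g_k$ borders the tip of $y$ on the left side of $y$. Choose distinct times $t_1,\dots,t_k$ such that $g_{i-1}$ and $g_i$ are joined in $S\setminus\Gamma_{t_i}$, with $t_1$ immediately after $t_0$. Let $t_{k+1}$ be the time of the left move.

Choose distinct points $z_i\in g_i$. Let $l_i$ and $r_i$ be very short trivial arcs leaving $z_i$ to the left and to the right, with tips $z_i^-$ and $z_i^+$. We take $z_0$ close to $w$, with $z_0^-=w$. Add $z_i$ as a vertex which carries $l_i$ from $t_i$ to $t_{i+1}$, in the cyclic sense, and $r_i$ for the rest of the turn.

Note that an arc ending at $z_i^-$ can be switched with $r_i$. Afterwards it ends at $z_i^+$, and $z_i$ carries $l_i$. We make the transitions as follows, each within a very short time.

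\smallskip
{\bf Step 1}: At $t_0$, switch $b_v$ with $r_0$. Then use a right move to return $b_v$ to its old position, except that it ends just to the right of $w$. Use this new tip in place of $w$ for the rest of its interval in the tour. The arc $l_0$ occupies $w$ only until $t_1$, so no conflict arises.

\smallskip
{\bf Step 2}: At $t_i$, for $1\leq i\leq k$, make a right move from $l_{i-1}$ to an arc ending at $z_i^-$. This is possible by the choice of $t_i$. Switch this arc with $r_i$. Then make a right move at $z_{i-1}$ to $r_{i-1}$.

\smallskip
{\bf Step 3}: At $t_{k+1}$, make a right move from $l_k$ to the arc which runs backwards along the left side of $y$ until it is close to $v'$, and then follows $y'$. This arc and $y$ face each other on their left sides. Switch them near $v'$, so that $v'$ now carries $y'$. Then make a right move at $z_k$ to $r_k$.

\smallskip
The left move at $v'$ has become a switch, and we have introduced no left moves. The new edges form the path $v,z_0,\dots,z_k,v'$.
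\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:sharp}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\phi(x)<x$ for some arc $x$. Lemma~\ref{lem:chain} gives an overtwisted movie with one vertex, all of whose arcs are non-trivial. We conclude by Lemma~\ref{lem:disc}.

Now suppose that $\phi$ is right-veering. Right-veering open books with page a one-holed torus are tight \cite{hkm3}, so $S$ is not a one-holed torus. By Theorem~\ref{thm:tight}, condition (b) fails at some boundary component. Propositions~\ref{prop:bud} and~\ref{prop:disjoint} give a bud and an overtwisted movie disjoint from it.

We can replace the bud by any number of disjoint parallel copies. At a right move the copies move one at a time, starting with the rightmost, and at the left move we start with the leftmost. Using Proposition~\ref{prop:graft}, graft copies onto the overtwisted movie until all its original vertices have valence at least two.

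The only vertices of valence at most one now belong to buds, and all their arcs are non-trivial. Lemma~\ref{lem:disc} gives the required disc.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Theorem~\ref{thm:tight} gives (3)$\Rightarrow$(2), and (2)$\Rightarrow$(1) is clear. For (1)$\Rightarrow$(3), we exhibit for each excluded value $c$ an overtwisted open book all of whose FDTCs equal $c$.

For $c=1$ take $T_{C_1}\cdots T_{C_4}T_E^{-2}$ on the four-holed sphere \cite[Theorem 4.1]{ikv}. For $c=0$ take the open book of the figure-eight knot, which is not right-veering. For $n\geq2$, the $(n,1)$-cable of this knot supports the same overtwisted structure \cite{bev} and has FDTC $1/n$ \cite{kr}. Negative powers of these monodromies realize all negative rational numbers. They are not right-veering, and hence are overtwisted.
\end{proof}

\section{Questions and comments}

The procedure of \cite{ik} simplifies a given disc. Ours adds vertices of valence two which are not strongly essential, so it does not establish the stronger condition {\bf(SE)} proposed there.

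\begin{question}
Does every overtwisted open book contain a transverse overtwisted disc all of whose negative elliptic points are strongly essential?
\end{question}

Corollary~\ref{cor:sharp} determines which coefficients force tightness when the same condition is imposed at every boundary component and the number of components is arbitrary. For a fixed number of components more may be true. For example, $c=1$ suffices for pseudo-Anosov monodromy with connected binding \cite{hkm2}.

\begin{question}
Is every open book with two boundary components and FDTCs $(1,\frac32)$ tight?
\end{question}

\end{document}
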